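# Testing monotonicity in several dimensions via local Chebyshev tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far a function on $[0,1]^d$, $d\ge2$, must be from the coordinatewise monotone functions for the departure to be detectable in noise. The answer covers every Hölder smoothness $s>0$ of the alternative and every $\mathbb L_p$ distance, $1\le p\le\infty$, with no smoothness assumed under the null hypothesis. It identifies both the power of $n$ and the power of $\log n$: our upper and lower bounds differ by a factor of order at most $(\log\log n)^4$. Five exponents occur, and testing can be polynomially easier or polynomially harder than estimation. One test, of non-asymptotic level, attains all the upper bounds simultaneously. It needs only a bound on second moments, and the same rates hold in white noise, in regression with unknown heteroscedastic errors, and for densities.

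## 1. Introduction

Let $d\ge2$, and let a process $F_n$ be observed on the cube $\Omega=[0,1]^d$ according to the white noise model
$$
dF_n(x)=f(x)\,dx+\frac{\sigma}{\sqrt n}\,dW(x). \tag{1.1}
$$
Here $f\in\mathbb L_2(\Omega)$ is unknown, $\sigma$ is known and $W$ is a Brownian sheet. Order $\Omega$ coordinatewise, and let $\mathcal M$ be the cone of all non-decreasing functions from $\Omega$ to $\mathbb R$. We wish to test $H_0:f\in\mathcal M$. The question is how large
$$
\Delta_p(f)=\inf_{g\in\mathcal M}\|f-g\|_p
$$
must be for reliable detection, when $f$ has Hölder smoothness $s$. A finite $p$ measures global departures and $p=\infty$ measures local ones.

The existing optimality theory is essentially univariate. For global departures, Baraud, Huet and Laurent [3] bound the $\mathbb L_2$ separation rate of a multiple test. Juditsky and Nemirovski [18] show that, for smooth signals, testing in $\mathbb L_p$ is as hard as estimating $f$, up to logarithmic factors. For local departures, optimal multiscale tests are due to Dümbgen and Spokoiny [10] and to Baraud, Huet and Laurent [4]. Akakpo, Balabdaoui and Durot [2] use local least concave majorants to obtain one test that has exact level and reaches the optimal rate $(\log n/n)^{s/(2s+1)}$ for all $s\le2$. They raise the problem of treating unknown error laws, heteroscedastic regression and densities. Other multiscale tests for such models are given by Chetverikov [8] and by Dümbgen and Walther [11].

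Much less is known when $d\ge2$. Tests have been proposed by Chetverikov [8], Fang and Seo [13], and Wang and Ghosal [22]. As far as we know, the separations they guarantee are no smaller than the estimation rate $n^{-s/(2s+d)}$, and the minimax rates have not been determined. Song, Chen and Kato [21] point out the same gap for concavity. For monotone distributions on a discrete grid, Acharya, Daskalakis and Kamath [1] give a test in total variation that is optimal when the grid is fine enough. This corresponds to one of our regimes, with $p=1$ and $s$ small.

In this paper we find the minimax rate for all $d\ge2$, $s>0$ and $p\in[1,\infty]$, up to a power of $\log\log n$. Like that of [2], our test combines many local tests, has guaranteed level over the whole of $\mathcal M$, and does not need to know the smoothness. The rates are not those suggested by estimation. For $s<1$ and $p<\infty$ they are faster by a power of $n$. In supremum distance the exponent stops improving at $s=d/(d-1)$, so the direct analogue of the theorem of [2] is false.

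Several ingredients have known antecedents. Monotone confidence bands come from [9], energy tests from [17], and linear tests between convex sets from [14]. Polynomial approximation and moment matching come from [16, 18, 19]; see also [7], and [24] for the growth of Chebyshev polynomials. Lemmas 6.2 and 6.3 adapt arguments from property testing [6, 12, 15], and Lemma 6.5 is a one-sided John–Nirenberg inequality in the spirit of [20]. The main new device is a Chebyshev statistic summed over ordered pairs of cells. It bounds the number of violations far below the noise level, and a combinatorial argument turns that bound into one on $\Delta_p(f)$.

Section 2 defines the test, and Section 3 gives its power and the minimax rates. Section 4 treats regression and densities. Section 5 is a discussion, and Section 6 contains the proofs.

## 2. Testing procedure

The observation (1.1) is sufficient for $n$ independent copies $Z_1,\dots,Z_n$ of the same model with $n=1$, and these can be generated from it by randomization. We use only that the $Z_i$ are i.i.d. random linear functionals with
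$$
\mathbb E Z_i(u)=\langle f,u\rangle,\qquad \operatorname{Var}Z_i(u)\le\sigma^2\|u\|_2^2,\qquad u\in\mathbb L_2(\Omega). \tag{2.1}
$$
Dividing the data by $\sigma$, we take $\sigma=1$.

Let $|x|$ be the maximum norm, and let $\mathbf 1=(1,\dots,1)$. With $r=\lceil s\rceil-1$, the Hölder ball $\mathcal F(s,R)$ consists of the functions whose partial derivatives of orders $0,\dots,r$ are bounded by $R$, those of order $r$ being $(s-r)$-Hölder with constant $R$. Put
$$
L=\lceil\log_2n\rceil,\qquad \ell=\log L,\qquad h_j=2^{-j}.
$$
The *cells of level $j$* are the dyadic cubes of side $h_j$. They are closed on the left, and also on the right at the boundary of $\Omega$, so that they partition $\Omega$. We write $f_Q$ for the mean of $f$ on $Q$, and $P_jf$ for the corresponding step function. Cells of one level are ordered by their lower corners, and $[q,q']$ is the set of cells between $q$ and $q'$. If $g\in\mathcal M$, then $P_jg\in\mathcal M$.

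Let $B_0$ and $B_1$ be the smallest odd integers exceeding $8\log(2^{dL+2}L/\alpha)$ and $8\log(8d(L+1)^7/\alpha)$. Form $B_0$ *pilot groups* of size $n_0$ and $B_1$ *test groups* of size $n_1$, all disjoint, where
$$
n_0=\lfloor n/(2B_0)\rfloor,\quad n_1=\lfloor n/(2B_1)\rfloor,\quad n_2=\lfloor n_1/2\rfloor,\quad n_3=\lfloor n_1/L\rfloor .
$$
Thus $n_0\asymp n/L$ and $n_1\asymp n/\ell$. If $n$ is too small for all these sizes to be positive, we never reject.

**The pilot step.** For a cell $Q$ of level $j\le L$, average $Z_i(1_Q/|Q|)$ over each pilot group. Let $\hat f_Q$ be the median of these averages, rounded to a multiple of $1/n$. The rounding makes the pilot countably valued, which settles all questions of measurability. Set
$$
b_j=6\,(2^{jd}/n_0)^{1/2}.
$$
A function $g$ is *compatible* if $|g_Q-\hat f_Q|\le b_j/2$ for every cell $Q$ of every level $j\le L$. Let $\mathcal G$ be the set of compatible functions in $\mathcal M$. If $\mathcal G$ is empty, we reject $H_0$. Suppose from now on that it is not.

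Let $\mathcal K(s,R)$ be the set of compatible functions in $\mathcal F(s,R)$. The *candidates* are the non-empty sets $\mathcal K(s,R)$ for which $R\in\{1,\dots,L\}$ and $s\in(0,L]$ is a multiple of $1/((d-1)L)$.

Let $j_1$ be the first level with $b_j\ge h_j$. A cell $Q$ of level $j\in[j_1,L]$ is *flat* if both its diagonal neighbours $Q^\pm=Q\pm h_j\mathbf 1$ lie in $\Omega$ and $\hat f_{Q^+}-\hat f_{Q^-}\le2b_j$. On a flat cell, every $g\in\mathcal G$ takes its values in
$$
I_Q=[\hat f_{Q^-}-b_j/2,\ \hat f_{Q^+}+b_j/2],\qquad |I_Q|\le3b_j .
$$
Let $A_j$ be the union of the flat cells of level $j$ that lie in no larger flat cell. For $j<j_1$ it is empty. Let $\operatorname{osc}_l g(x)$ be the oscillation of $g$ on the cell of level $l$ containing $x$.

**Lemma 2.1.** *Suppose that, on each flat cell $Q$, the function $g$ is non-decreasing with values in $I_Q$. Then for $l\ge j$ and $1\le p<\infty$,*
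$$
\int_{A_j}(\operatorname{osc}_l g)^p\le d\,(3b_j)^p\,2^{j-l}|A_j| .
$$

We now define three kinds of local tests. Each statistic is computed in every test group, and the decision is based on the median of the $B_1$ values.

**Linear tests.** Let $\mathcal K$ be a candidate at $\mathbb L_2$ distance $\delta_{\mathcal K}>0$ from $\mathcal M$. Normalize the element of least norm in the closure of the convex set $\mathcal K-\mathcal M$. Since $\mathcal M$ is a cone, this gives a unit vector $u$ with
$$
\langle g,u\rangle\le0\ \text{ for }g\in\mathcal M,\qquad \langle g,u\rangle\ge\delta_{\mathcal K}\ \text{ for }g\in\mathcal K .
$$
The statistic is the group average of $Z_i(u)$. We reject if the median exceeds $2/\sqrt{n_1}$.

**Energy tests.** For $j\le l<L$ with $A_j\neq\emptyset$, put
$$
E_{jl}(f)=\int_{A_j}(P_{l+1}f-P_lf)^2=\sum_{i=1}^{D}\langle f,u_i\rangle^2,\qquad \bar E_{jl}=9d\,b_j^22^{j-l}|A_j| .
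$$
Here the $u_i$ are orthonormal Haar functions and $D\le2^{(l+1)d}|A_j|$. The statistic is $\sum_i\bar Z'(u_i)\bar Z''(u_i)$, where $\bar Z'$ and $\bar Z''$ are averages over two disjoint subgroups of size $n_2$. We reject if the median exceeds $\frac32\bar E_{jl}+6\sqrt D/n_2$.

**Chebyshev tests.** An *item* $e$ of level $l$ is a cell $q$ or a pair of cells $q\le q'$, $q\ne q'$. Its contrast and weight are, respectively,
$$
u_e=\frac{1_q}{|q|},\quad w_e=1,\qquad\text{or}\qquad u_e=\frac{1_{q'}-1_q}{|q|},\quad w_e=\frac1{\#[q,q']} .
$$
By summing harmonic series, the pairs containing a given cell have total weight at most $2(1+L)^d$.

We consider families $\mathcal E$ of items of level $l$, in which each item carries an interval $I_e=[c_e,c_e+v]$ of common length $v$. There are two types.

- **Type I**, indexed by a candidate $\mathcal K$ and by $j\le l\le L$. Here $v=b_j$. The family contains the pairs with $\sup_{g\in\mathcal K}\langle g,u_e\rangle\le v$, with $I_e=[0,v]$. Its *degrees* are the odd $m\le L$.
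- **Type II**, indexed by $i\le j\le l\le L$. Here $v=6b_j$ and $S=A_i\cup\dots\cup A_j$. The family contains the pairs that have at least one cell in $S$ and satisfy $\sup_{g\in\mathcal G}\langle g,u_e\rangle\le v$, with $I_e=[0,v]$. It also contains each cell $q\subset S$ twice, once with $c_e=\inf_{\mathcal G}g_q$ and once with $c_e+v=\sup_{\mathcal G}g_q$. Its degrees are the even $m\in[2,L]$.

Let $T_m$ be the Chebyshev polynomial of degree $m$, and set
$$
\Phi(f)=\sum_{e\in\mathcal E}w_e\,T_m\Big(1-2\,\frac{\langle f,u_e\rangle-c_e}{v}\Big)
=\frac12\Big(\frac4v\Big)^m\sum_{e\in\mathcal E}w_e\prod_{k=1}^m\big(r_{ek}-\langle f,u_e\rangle\big),
$$
where the roots $r_{ek}$ lie in $I_e$. The statistic $\hat\Phi$ replaces $\langle f,u_e\rangle$ in the $k$th factor by the average of $Z_i(u_e)$ over the $k$th of $m$ disjoint subgroups of size $n_3$. Write $w(\mathcal E)=\sum_ew_e$, and $e\sim e'$ when two items share a cell.

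**Lemma 2.2.** *If $f$ is compatible, then given the pilot, $\hat\Phi$ has mean $\Phi(f)$ and variance at most*
$$
V=\Big[\frac{16}{v^2}\Big((v+2b_l)^2+\frac{2^{ld+1}}{n_3}\Big)\Big]^m\sum_{e\sim e'}w_ew_{e'} .
$$

For each family and each of its degrees, we reject if the median exceeds $w(\mathcal E)+2\sqrt V$. The parities matter. In Type I, an odd degree keeps each value of $T_m$ below $1$ for every monotone $f$, however rough. In Type II, an even degree keeps it above $-1$ for every alternative.

Let $\Psi_n$ be the test that rejects $H_0$ when $\mathcal G$ is empty or some local test rejects. It depends on none of $s$, $R$, $p$.

**Theorem 2.1.** *Under (2.1), for every $n$ and $\alpha\in(0,1)$,*
$$
\sup_{f\in\mathcal M}\mathbb P_f(\Psi_n\text{ rejects})\le\alpha .
$$

## 3. Performance of the test

Fix $\alpha,\beta>0$ with $\alpha+\beta<1$. Positive constants $c,C$ may depend on $d,s,p,R,\sigma,\alpha,\beta$, and $n$ is assumed large enough in terms of these.

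### 3.1. Power of the test

The first result lists what must hold when the test accepts.

**Proposition 3.1.** *For every $f$, with probability at least $1-\alpha/L$, either $\Psi_n$ rejects or all of the following hold:*

*(a) $f$ is compatible and $\mathcal G\neq\emptyset$;*

*(b) $\delta_{\mathcal K}\le4/\sqrt{n_1}$ for every candidate $\mathcal K$ containing $f$;*

*(c) $E_{jl}(f)\le3\bar E_{jl}+24\sqrt D/n_2$ for every energy test;*

*(d) $\Phi(f)\le w(\mathcal E)+4\sqrt V$ for every Chebyshev test.*

To use (b), we need to compare $\Delta_p$ with $\Delta_2$. The comparison depends on the sign of
$$
\theta=1-(\min(s,2)-1)(d-1).
$$
We have $\theta>0$ if and only if $s<d/(d-1)$. We have $\theta=0$ if $s=d/(d-1)$, and also if $d=2$ and $s\ge2$.

**Proposition 3.2.** *Let $f\in\mathcal F(s,R)$ and $\Delta_2(f)<\delta\le1/2$. Then*
$$
\Delta_\infty(f)\le C\times\begin{cases}\delta^{2s/(2s+d)},&\theta>0,\\ \big(\delta^2\log^d(1/\delta)\big)^{1/(d+1)},&\theta=0,\\ \delta^{2/(d+1)},&\theta<0,\end{cases} \tag{3.1}
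$$
*and, for $2<p<\infty$,*
$$
\Delta_p(f)\le C\,\delta^{2/p}\big(\delta^{2s/(2s+d)}+\delta^{2/(d+1)}\big)^{1-2/p}. \tag{3.2}
$$

### 3.2. Uniform separation rates

For a test $\Psi$, let $\rho(\Psi,\mathcal F,\Delta)$ be the infimum of the $\rho>0$ such that $\Psi$ has power at least $1-\beta$ at every $f\in\mathcal F$ with $\Delta(f)\ge\rho$. For $1\le p<\infty$, define
$$
r_n(s,p)=\begin{cases}
\dfrac1{\log^2n}\Big[\Big(\dfrac{\log n}n\Big)^{\frac1{d+2}}+\Big(\dfrac{\log n}n\Big)^{\frac{s+(1-s)/p}{2s+d}}\Big]+n^{-\frac{2s}{4s+d}},& s<1,\\[3mm]
\dfrac1{\log^2n}\Big(\dfrac{\log n}n\Big)^{\frac s{2s+d}}+n^{-\frac{p+d-1}{p(d+1)}},& s\ge1 .
\end{cases} \tag{3.3}
$$
For $p=\infty$, define
$$
r_n(s,\infty)=\begin{cases}(\log n/n)^{s/(2s+d)},&\theta>0,\\ (\log^dn/n)^{1/(d+1)},&\theta=0,\\ n^{-1/(d+1)},&\theta<0.\end{cases} \tag{3.4}
$$

**Theorem 3.1.** *Under (2.1), for all $d\ge2$, $s>0$, $R>0$ and $1\le p\le\infty$,*
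$$
\rho\big(\Psi_n,\mathcal F(s,R),\Delta_p\big)\le C(\log\log n)^4\,r_n(s,p).
$$
*For $p=\infty$, a test of level $\alpha$ that knows $s$ and $R$ attains $Cr_n(s,\infty)$.*

No test does better, apart from the iterated logarithm.

**Theorem 3.2.** *In model (1.1), for all $d\ge2$, $s>0$, $R>0$ and $1\le p\le\infty$, every test $\Psi$ of level $\alpha$ satisfies*
$$
\rho\big(\Psi,\mathcal F(s,R),\Delta_p\big)\ge c\,r_n(s,p).
$$

Each term of (3.3) comes from a different kind of alternative. For $s<1$, the first comes from many slight violations along a linear trend, and the second from violations on the steep parts of a staircase. The second exceeds the first exactly when $p>1+2/d$. The third is the signal detection rate, and it dominates for small $s$.

For $s\ge1$, the first term again comes from many slight violations. The second comes from a single violation along an edge of the cube, which a non-smooth monotone function can imitate. It dominates when $p>2$ and
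$$
s\ge\frac{d(p+d-1)}{(d-1)(p-2)} .
$$
Beyond this point, more smoothness does not help.

## 4. Testing procedure in regression and density frameworks

Consider first i.i.d. pairs $(X_i,Y_i)$, with $X_i$ uniform on $\Omega$ and
$$
\mathbb E(Y_i\mid X_i)=f(X_i),\qquad \mathbb E(Y_i^2\mid X_i)\le\sigma^2. \tag{4.1}
$$
The conditional law of $Y_i$ is otherwise unknown, and may be discrete, heavy-tailed or heteroscedastic. Level and power are required uniformly over these laws. Consider also i.i.d. observations
$$
X_1,\dots,X_n\quad\text{with density }f\le\sigma^2\text{ on }\Omega. \tag{4.2}
$$
Property (2.1) holds with $Z_i(u)=Y_iu(X_i)$ in the first model and $Z_i(u)=u(X_i)$ in the second. So $\Psi_n$ applies without change.

**Theorem 4.1.** *Theorems 2.1, 3.1 and 3.2 hold in model (4.1). They hold in model (4.2) provided $R>1$ and $\sigma>1$.*

## 5. Discussion

### 5.1. Comparison with the estimation rate

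For $p\le2$, the rate $n^{-s/(2s+d)}$ is never optimal for testing. It is beaten by a power of $n$ when $s<1$, and by more than $(\log n)^{3/2}$ when $s\ge1$. For $p=\infty$ and $s=2$, analogy with [2] suggests the rate $(\log n/n)^{2/(d+4)}$. The true rate is slower: $(\log^2n/n)^{1/3}$ for $d=2$, and $n^{-1/(d+1)}$ for $d\ge3$.

### 5.2. Testing convexity

Parts of the argument apply to other cones. They confirm the exponent that [21] suggests for the multivariate curvature problem.

**Proposition 5.1.** *In model (1.1) with $s\ge2$, the minimax $\mathbb L_2$ separation rate for testing convexity over $\mathcal F(s,R)$ lies between $c(\log n)^{-2}(\log n/n)^{s/(2s+d)}$ and $C(\log n/n)^{s/(2s+d)}$.*

### 5.3. Possible extensions

We have not removed the factor $(\log\log n)^4$ for finite $p$. The test needs a known bound $\sigma$, and we do not treat an unknown design density. The edge terms are specific to the cube. Finally, the constants were chosen to simplify the proofs, and we make no claim about moderate sample sizes.

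## 6. Proofs

### 6.1. Proofs for Section 2 and of Proposition 3.1

**Proof of Lemma 2.1.** The cells of level $l$ in a flat cell $Q$ of level $j$ split into at most $d2^{(l-j)(d-1)}$ chains $q,q+h_l\mathbf 1,\dots$. Along a chain, the oscillations of $g$ add up to at most $3b_j$, so their $p$th powers add up to at most $(3b_j)^p$. Multiply by $|q|=2^{(j-l)d}|Q|$ and sum. ∎

**Proof of Lemma 2.2.** Unbiasedness follows from the independence of the factors.

The values of $\langle\cdot,u_e\rangle$ at two compatible functions differ by at most $2b_l$. In Type II, this value lies in $I_e$ for every element of $\mathcal G$. In Type I, it is non-negative on $\mathcal G$ and at most $v$ on $\mathcal K$. So in both cases $\langle f,u_e\rangle$ is within $2b_l$ of $I_e$, and $a_{ek}=r_{ek}-\langle f,u_e\rangle$ satisfies $|a_{ek}|\le v+2b_l$.

Write the $k$th average as $\langle f,\cdot\rangle+\xi_k$. Expanding the products gives one term for each $U\subset\{1,\dots,m\}$, namely
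$$
\pm\sum_ew_e\prod_{k\notin U}a_{ek}\prod_{k\in U}\xi_k(u_e).
$$
These terms are uncorrelated. On the span of the $u_e$, each $\xi_k$ has covariance at most $n_3^{-1}$ times the identity. Hence $\bigotimes_{k\in U}\xi_k$ has covariance at most $n_3^{-|U|}$ times the identity. The term indexed by $U\ne\emptyset$ therefore has variance at most
$$
(v+2b_l)^{2(m-|U|)}\,n_3^{-|U|}\sum_{e,e'}w_ew_{e'}|\langle u_e,u_{e'}\rangle|^{|U|}.
$$
The inner product vanishes unless $e\sim e'$, and is at most $2^{ld+1}$ in absolute value. Summing over $U$ gives the result. ∎

**Proof of Theorem 2.1 and Proposition 3.1.** If $B$ independent variables each fall in an interval with probability at least $3/4$, their median misses it with probability at most $e^{-B/8}$, by Hoeffding's inequality. There are at most $2^{dL+1}$ cells of level at most $L$. By Chebyshev's inequality, $f$ is therefore compatible with probability at least $1-\alpha/(2L)$.

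Condition on such a pilot, with $\mathcal G\ne\emptyset$. The energy statistic has mean $E=E_{jl}(f)$ and variance at most $2E/n_2+D/n_2^2$. Twice its standard deviation is thus at most $E/2+6\sqrt D/n_2$. There are at most $4d(L+1)^6$ local tests. So, outside an event of probability $\alpha/(2L)$, the medians of the three kinds differ from $\langle f,u\rangle$, $E$ and $\Phi(f)$ by at most
$$
2/\sqrt{n_1},\qquad E/2+6\sqrt D/n_2,\qquad 2\sqrt V,
$$
respectively. Comparing with the thresholds proves Proposition 3.1.

If moreover $f\in\mathcal M$, then $f\in\mathcal G$ and $\langle f,u\rangle\le0$, and Lemma 2.1 gives $E\le\bar E_{jl}$. In Type II, all arguments of $T_m$ lie in $[-1,1]$. In Type I, they are at most $1$ and $m$ is odd. In both cases $\Phi(f)\le w(\mathcal E)$. So no test rejects. ∎

### 6.2. Some useful lemmas

In this subsection $1\le p<\infty$. We also write $\Delta_p$ for the distance to monotonicity on $[0,1]$, and the first lemma holds in that case too.

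**Lemma 6.1.** *Suppose that $f$ is bounded and that $f(x)-f(y)\le\tau(x)+\tau(y)$ for all $x\le y$ in a set $A$. Then, for all $g\in\mathcal M$ and $\varepsilon>0$,*
$$
\Delta_p(f)\le\|\tau1_A\|_p+2\varepsilon|A^c|^{1/p}+\|(|f-g|-\varepsilon)_+\|_p .
$$

*Proof.* The function $g^*(y)=\sup\{f(x)-\tau(x):x\in A,\ x\le y\}$, possibly equal to $-\infty$, is non-decreasing, and $|f-g^*|\le\tau$ on $A$. Truncate both $g^*$ and $f$ to $[g-\varepsilon,g+\varepsilon]$. The first truncation belongs to $\mathcal M$. It differs from the second by at most $\tau$ on $A$ and $2\varepsilon$ elsewhere. The second differs from $f$ by $(|f-g|-\varepsilon)_+$. ∎

**Lemma 6.2.** *Let $f$ be continuous, and let $f_{i,z}$, $z\in[0,1]^{d-1}$, be its restrictions to the lines in direction $i$. Then*
$$
\Delta_p(f)\le2\sum_{i=1}^d\Big(\int\Delta_p(f_{i,z})^p\,dz\Big)^{1/p}.
$$

*Proof.* Let $S_i$ replace each $f_{i,z}$ by its non-decreasing rearrangement. Rearrangement preserves continuity and pointwise order, and is a contraction in $\mathbb L_p$ and $\mathbb L_\infty$. So $S_i$ preserves monotonicity in the other directions, and $S_1\cdots S_df\in\mathcal M$. Contraction and telescoping give $\|f-S_1\cdots S_df\|_p\le\sum_i\|f-S_if\|_p$. Finally, rearrangement fixes non-decreasing functions almost everywhere, so it moves $f_{i,z}$ by at most $2\Delta_p(f_{i,z})$. ∎

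**Lemma 6.3.** *Mark some items of level $l$, of total weight $W$. Call a cell* bad *if the marked items containing it have total weight at least $1/2$. There are at most $4W$ bad cells. If $q\le q'$ are not bad, there is $r\in[q,q']$ such that neither $(q,r)$ nor $(r,q')$ is a marked pair.*

*Proof.* An item contains at most two cells, which gives the first claim. The pairs $(q,r)$ and $(r,q')$ have weight at least $1/\#[q,q']$. So fewer than half of the cells $r\in[q,q']$ form a marked pair with $q$, and likewise for $q'$. ∎

**Lemma 6.4.** *Given positive $c_1,C_1,C_2$, there is $C_3\ge1$ such that the following holds with $\eta=C_3\ell^4/L^2$. Assume Proposition 3.1(d). Let $\mathcal E$ be a family of Type II, or of Type I with $f\in\mathcal K$. Suppose that $l-j\le C_1\ell$, and that $w(\mathcal E)\le L^{C_1}N$ for some $N\ge n^{c_1}$. Then the items for which $\langle f,u_e\rangle$ is farther than $\eta v$ from $I_e$ have total weight at most $L^{-C_2}N$.*

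*Proof.* We have $b_l/v\le L^C$, $2^{ld+1}/n_3\le C\ell b_l^2$ and $\sum_{e\sim e'}w_ew_{e'}\le CL^dw(\mathcal E)$. Hence $V\le L^{Cm}N$. We can therefore choose $m\asymp L/\ell$, of the right parity, such that $\sqrt V\le N$.

Every value of $T_m$ in $\Phi(f)$ is at least $-1$. In Type II this is because $m$ is even. In Type I it is because $f\in\mathcal K$ forces $\langle f,u_e\rangle\le v$. For the items in the statement, the value is at least
$$
T_m(1+2\eta)\ge\tfrac12(1+2\sqrt\eta)^m\ge\tfrac12e^{m\sqrt\eta}\ge\tfrac12L^{c\sqrt{C_3}}.
$$
By (d), their total weight $W$ satisfies $\frac12L^{c\sqrt{C_3}}W\le2w(\mathcal E)+4N\le6L^{C_1}N$. Take $C_3$ large. ∎

For a continuous $\varphi$ on $[0,1]$ and an interval $I$, let $\lambda_I(\varphi)$ be the distance from $\varphi$ to the non-decreasing functions in $\mathbb L_2(I,dt/|I|)$.

**Lemma 6.5.** *If $\lambda_I(\varphi)\le a$ for all intervals $I$, with $a>0$, and $p>2$, then $\Delta_p(\varphi)^p\le Ca^{p-2}\Delta_2(\varphi)^2$.*

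*Proof.* Let $G$ be a primitive of $\varphi$. On any interval, the $\mathbb L_2$ projection of $\varphi$ on the non-decreasing functions is the slope of the greatest convex minorant of $G$ on that interval [5]. Call $I$ a *block of slope $u$* if this local minorant is linear with slope $u$. On such a block, $\varphi$ has mean $u$ and $\int_I(\varphi-u)^2\le a^2|I|$.

The projection on $[0,1]$ equals $\varphi$ almost everywhere outside a disjoint union of blocks, and on each of these it equals the slope. Fix one of them, $I=[x_0,x_1]$, of slope $u_0$. For $u>u_0$, let
$$
O_u=\Big\{x\in I:\ G(x)-ux>\min_{x_0\le y\le x}\big(G(y)-uy\big)\Big\}.
$$
The function $G(y)-uy$ attains its minimum over $I$ at $x_1$. So $O_u$ is an open subset of $(x_0,x_1)$ whose components are blocks of slope $u$. The sets $O_u$ decrease with $u$, and $O_u$ contains $\{\varphi>u\}\cap(x_0,x_1)$. Jensen's inequality on the components gives
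$$
a^2|O_{u_0+a}|\le\int_I(\varphi-u_0)^2,\qquad 4a^2|O_{u+2a}|\le\int_{O_u}(\varphi-u)^2\le a^2|O_u| .
$$
Thus the part of $I$ where $\varphi-u_0>(2k+1)a$ has measure at most $4^{-k}a^{-2}\int_I(\varphi-u_0)^2$, for every $k\ge0$. It follows that
$$
\int_I(\varphi-u_0)_+^p\le Ca^{p-2}\int_I(\varphi-u_0)^2 .
$$
The negative part is handled by considering $-\varphi(1-t)$. Sum over the blocks. ∎

### 6.3. Proof of Proposition 3.2

Take $g\in\mathcal M$ with $\|f-g\|_2\le\delta$. If $s\le1$, then $\|f-P_jg\|_\infty\le Rh_j^s+\delta h_j^{-d/2}$, and optimizing over $j$ gives (3.1).

Let now $s>1$ and $\kappa=\min(s,2)$. Write $x=(t,z)$, where $t$ is any one coordinate, and put $\lambda_I(z)=\lambda_I(f(\cdot,z))$. The gradient of $f$ is $(\kappa-1)$-Hölder. So, on $I$, the function $f(\cdot,z')-f(\cdot,z)$ is within $C|z'-z||I|^{\kappa-1}$ of a constant. Hence $\lambda_I$ is Lipschitz in $z$ with constant $C|I|^{\kappa-1}$. Also $\lambda_I\le C|I|\le C|I|^{\kappa-1}$.

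It follows that $\lambda_I(z')\ge\lambda_I(z)/2$ on a set of $z'$ of measure at least $c(\lambda_I(z)|I|^{1-\kappa})^{d-1}$. Since $g$ is monotone on each line,
$$
\lambda_I(z)^{d+1}\,|I|^{\theta}\le C\int_{I\times[0,1]^{d-1}}(f-g)^2 . \tag{6.1}
$$

Let $h=\delta^{2/(2\kappa+d)}$, so that $\delta^2h^{-\theta}=h^{\kappa(d+1)}$. For $|I|=h$, (6.1) gives $\lambda_I(z)\le Ch^\kappa$. On such an interval, $f(\cdot,z)$ is within $Ch^\kappa$ of each of its tangents. Therefore
$$
\partial_tf\ge-Ch^{\kappa-1}\quad\text{on }\Omega. \tag{6.2}
$$

Fix $z$ and $t<t'$. Partition $(t,t')$ into consecutive intervals $I_k$, $k\in\mathbb Z$, of lengths $(t'-t)2^{-|k|}/3$. Let $a_k$ be the mean of $f(\cdot,z)$ on $I_k$ minus its mean on $I_{k+1}$. Then $f(t,z)-f(t',z)=\sum_ka_k$ and $a_k\le C\lambda_{I_k\cup I_{k+1}}(z)$. Using (6.2) when $|I_k|<h$, and (6.1) otherwise,
$$
f(t,z)-f(t',z)\le Ch^\kappa+C\sum_{|I_k|\ge h}\big(\delta_k^2|I_k|^{-\theta}\big)^{1/(d+1)},
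$$
where $\delta_k^2$ is the integral of $(f-g)^2$ over $(I_k\cup I_{k+1})\times[0,1]^{d-1}$. Note that $\sum_k\delta_k^2\le2\delta^2$.

If $\theta>0$, then $\kappa=s$ and the sum is at most a geometric series of order $h^s$. If $\theta<0$, it is at most $C\delta^{2/(d+1)}$. If $\theta=0$, it has $O(\log(1/\delta))$ terms, and Hölder's inequality bounds it by $C(\delta^2\log^d(1/\delta))^{1/(d+1)}$. In the last two cases $h^\kappa\le\delta^{2/(d+1)}$.

Any $x\le y$ are joined by $d$ increasing segments parallel to the axes, and $\Delta_\infty(f)\le\max_{x\le y}(f(x)-f(y))$. This proves (3.1).

Finally, the quantities $\lambda_I(z)$ are at most $\Delta_\infty(f)\le C\delta^{2s/(2s+d)}$ if $\theta>0$. By (6.1), they are at most $C\delta^{2/(d+1)}$ if $\theta\le0$. Apply Lemma 6.5 on each line, and then Lemma 6.2, to obtain (3.2). ∎

### 6.4. Proof of Theorem 3.1 for $p=\infty$ and for $s\ge1$

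Let $f\in\mathcal F(s,R)$. Throughout Sections 6.4 and 6.5, we assume (a)–(d) of Proposition 3.1 and show that $\Delta_p(f)\le C\ell^4r_n(s,p)$. This suffices, since $\alpha/L\le\beta$ for large $n$. Let $J$ be the first level with $b_J\ge(2R+1)h_J^s$, so that
$$
b_J\asymp h_J^s\asymp(L/n)^{s/(2s+d)}.
$$

**The linear test.** Let $s'$ be the largest multiple of $1/((d-1)L)$ not exceeding $s$. For large $n$ we have $\lceil s'\rceil=\lceil s\rceil$, and $f$ belongs to the candidate $\mathcal K=\mathcal K(s',\lceil R\rceil)$. Since $d/(d-1)$ is such a multiple, $\theta$ has the same sign at $s'$ as at $s$. The constants in the proof of Proposition 3.2 stay bounded as $s'\to s$. As $s-s'\le1/L$, replacing $s$ by $s'$ changes the bounds below only by constant factors.

Consider the difference of two elements of $\mathcal K$. Its means at level $J$ are bounded by $b_J$. On a cubic block of $(r+1)^d$ such cells, it is within $Ch_J^s$ of a polynomial of degree at most $r$. Such a polynomial is determined by its means on those cells. By equivalence of norms and scaling, $\mathcal K$ has diameter at most $Cb_J$ in supremum norm.

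Fix $j=J+O(1)$, $j\ge J$, such that this diameter is at most $b_j/2$. By (b), there is $\tilde f\in\mathcal K$ with
$$
\|f-\tilde f\|_\infty\le b_j/2,\qquad \Delta_2(\tilde f)<\delta:=5/\sqrt{n_1}\asymp\sqrt{\ell/n}. \tag{6.3}
$$
Now (3.1), applied to $\tilde f$, proves the theorem for $p=\infty$. When $s$ and $R$ are known, use only the linear test for $\mathcal K(s,R)$, with $B_1$ a large constant. Then $\delta\asymp n^{-1/2}$, which proves the last assertion of the theorem.

**The Chebyshev test.** Let $s\ge1$ and $p<\infty$. Here and in Section 6.5, $k$ is the least integer with
$$
2^{-k}\le L^{-6p}. \tag{6.4}
$$
Consider the Type I family indexed by $\mathcal K$, $j$ and $l=j+2k$. By the bound on the diameter, it contains every pair with $\langle f,u_e\rangle<0$. Apply Lemma 6.4 with $N=2^{ld}$, and put $a=\eta b_j$. The pairs with $f_{q'}-f_q<-a$ have total weight at most $L^{-2p}N$.

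We must pass from cell means to values of $f$. We use the following consequence of Wongkew's bound on the volume of tubes around real algebraic varieties [23]. If a cube is divided into $M^d$ equal subcubes, the zero set of a non-zero polynomial of degree at most $r$ meets at most $C(d,r)M^{d-1}$ of them.

Fix a coordinate direction, with unit vector $\mathbf e$. For a positive multiple $t$ of $h_l$, let $D_t(x)=f(x+t\mathbf e)-f(x)$. Mark the pair $(q,q+t\mathbf e)$ if $D_t<-4a$ somewhere on $q$.

On each cell of level $j+k$, the functions $f$ and $D_t$ (where defined) are within $Ch_{j+k}^s\le a$ of Taylor polynomials of degree at most $r$. Let $\pi$ be the polynomial for $D_t$. If a pair is marked although $D_t$ has mean at least $-a$ on $q$, then $\pi+3a$ takes both signs on $q$. For each $t$, this happens for a fraction at most $C2^{-k}$ of the cells. Summing the weights over $t$ costs a factor $L$. So the marked pairs have total weight at most $CL^{-2p}N$, and by Lemma 6.3 the bad cells have measure at most $CL^{-2p}$.

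A line in direction $\mathbf e$ is cut into segments by the cells of level $l$. *Retain* a segment if both of the following hold:

- its cell and the next cell along the line exist and are not bad;
- the Taylor polynomial of $f$ is monotone along the segment.

The second condition excludes a fraction at most $r2^{-k}$ of the segments. Averaged over the lines, the discarded length is thus at most $CL^{-2p}$.

The endpoints of retained segments are left endpoints of cells that are not bad. By Lemma 6.3, $f$ decreases by at most $8a$ from one such point to a later one. Within a retained segment, $f$ is within $a$ of a monotone function, so it decreases by at most $12a$. Hence $f$ decreases by at most $32a$ between any two retained points of the line.

Take any $g\in\mathcal M$. Apply Lemma 6.1 on each line, with $\tau=16a$ and $\varepsilon=b_j/2$. By (6.3), $(|f-g|-\varepsilon)_+\le|\tilde f-g|$. Lemma 6.2 and minimization over $g$ then give
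$$
\Delta_p(f)\le C\big(\eta b_j+L^{-2}b_j+\Delta_p(\tilde f)\big).
$$
For $p\le2$, the last term is at most $\delta$. For $p>2$, (3.2) bounds it by $n^{-c}b_j+C(\ell/n)^{(p+d-1)/(p(d+1))}$. Since $\eta\asymp\ell^4/L^2$, the result follows. ∎

### 6.5. Proof of Theorem 3.1 for $s<1$ and $p<\infty$

Here $J\ge j_1$. Fix $g_0\in\mathcal G$, and let $g_1=P_Jg_0\in\mathcal M$. Then $\|f-g_1\|_\infty\le2b_J$, and in particular $g_1$ is bounded by a constant. By the choice of $J$, every cell of level $J$ that does not touch $\partial\Omega$ is flat. So $A=\bigcup_{j\le J}A_j$ satisfies $|A^c|\le2dh_J$. Put
$$
\omega^p=\max_{j_1\le j\le J}h_jb_j^{p-1}.
$$
The sequence is geometric, so the maximum is attained at an endpoint, and
$$
\omega\asymp(L/n)^{1/(d+2)}+(L/n)^{(s+(1-s)/p)/(2s+d)} .
$$
Below, $j$ ranges over $[j_1,J]$. We use repeatedly that $b_{j+1}=2^{d/2}b_j\ge2b_j$.

**Step 1: the sizes of the sets $A_j$.** We claim that
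$$
\sum_j|A_j|\,b_j/h_j\le C,\qquad\text{and hence}\qquad\sum_j|A_j|\,b_j^p\le C\omega^p. \tag{6.5}
$$
The term $j=j_1$ is bounded. For $j_1\le j<J$, the set $A_{j+1}$ is covered by cells of level $j$ that are not flat. Those touching $\partial\Omega$ have measure at most $2dh_j$, and contribute at most $C\sum_jb_j\le C$ in all. Extend $g_1$ to $\mathbb R^d$ by projecting on $\Omega$. The other non-flat cells lie in
$$
H_j=\{x\in\Omega:\ g_1(x+2h_j\mathbf 1)-g_1(x-2h_j\mathbf 1)>b_j\}.
$$

Fix a diagonal line $t\mapsto x+t\mathbf 1$. Along it, $g_1$ is monotone with total increase at most $C$. Going from the finest level to the coarsest, select as many intervals $[t-2h_j,t+2h_j]$ as possible, one at a time, each centred in $H_j$ and disjoint from all those selected before. If $N_j$ intervals are selected at level $j$, then $\sum_jN_jb_j\le C$.

Every point of $H_j$ on the line is within $4h_j$ of the centre of a selected interval of some level $i\ge j$. So the trace of $H_j$ has length at most $8h_j\sum_{i\ge j}N_i$. Moreover,
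$$
\sum_jb_j\sum_{i\ge j}N_i\le2\sum_iN_ib_i\le C .
$$
Integrating over the diagonal lines proves (6.5). In particular $|A_j|\le Ch_j/b_j\le C2^{j_1-j}$.

**Step 2: the fine details of $f$.** Let $\phi_l=P_{l+1}f-P_lf$, and define $\Gamma=\sum_{l\ge j+k}|\phi_l|$ on $A_j$. Then $|f-P_lf|\le\Gamma$ on $A_j$ for all $l\ge j+k$. We claim that
$$
\|\Gamma1_A\|_p\le C\big(L^{-2}\omega+\gamma\big),\qquad \gamma=(\ell/n)^{2s/(4s+d)}. \tag{6.6}
$$
Choose $l^*$ with $h_{l^*}^s\asymp\gamma$. Then $J<l^*<L$. Since $|\phi_l|\le Rh_l^s$, the levels $l>l^*$ contribute at most $C\gamma$ pointwise. For $j+k\le l\le l^*$, property (c) gives
$$
\|\phi_l1_{A_j}\|_2^2\le C\big(b_j^22^{j-l}|A_j|+|A_j|^{1/2}y_l\big),\qquad y_l=\ell\,2^{ld/2}/n, \tag{6.7}
$$
and $y_{l^*}\asymp\gamma^2$.

If $p\le2$, Hölder's inequality and (6.5) give
$$
\|\phi_l1_{A_j}\|_p\le C\big(2^{(j-l)/2}\omega+|A_j|^{1/4}y_l^{1/2}\big).
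$$
Summing over $j$ and $l$, and using (6.4), proves (6.6).

Let $p>2$. Comparing $f$ with $g_0$, whose oscillation on the cells forming $A_j$ is at most $3b_j$, shows that $|\phi_l|\le Cb_l$ on $A_j$. So $|\phi_l|\le CM_l$ there, with $M_l=\min(b_l,h_l^s)$. By (6.7),
$$
\|\phi_l1_{A_j}\|_p^p\le C\big(M_l^{p-2}b_jh_l+|A_j|^{1/2}M_l^{p-2}y_l\big).
$$
With $i=\min(l,J)$ we have $M_l\le b_i$, so
$$
M_l^{p-2}b_jh_l\le\frac{b_j}{b_i}\,\frac{h_l}{h_i}\,h_ib_i^{p-1}\le2^{j-l}\omega^p .
$$
The $p$th roots of these terms sum to at most $CL2^{-k/p}\omega\le CL^{-2}\omega$.

For the other term, if $l\le J$ then
$$
M_l^{p-2}y_l\le b_J^{p-2}y_J\le Cb_J^ph_J^{d/2}\le Cb_J\,\omega^p\le n^{-c}\omega^p .
$$
If $J\le l\le l^*$, then $M_l^{p-2}y_l\le h_l^{s(p-2)}y_l$. This last sequence is geometric. Its first term is at most $n^{-c}\omega^p$, and its last is of order $\gamma^p$. Its $p$th roots sum to at most $C\gamma$ if it increases, and to at most $Ln^{-c/p}\omega$ otherwise. Since $\sum_j|A_j|^{1/(2p)}\le C$, (6.6) follows.

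**Step 3: the Chebyshev tests.** For each $j$, take the Type II family of level $l=j+k$ with $S=S_j=A_{j-k}\cup\dots\cup A_j$ and $v=6b_j$. By (6.5), $|S_j|\le L^Ch_j/b_j$. So Lemma 6.4 applies with $N=2^{ld}h_j/b_j\ge n^c$.

Mark the items for which $\langle f,u_e\rangle$ is farther than $6\eta b_j$ from $I_e$. Let $\mathcal B_j$ be the union of the bad cells contained in $S_j$. By Lemma 6.3, $|\mathcal B_j|\le4L^{-C_2}h_j/b_j$. Since $b_{j+k}\le L^Cb_j$, we may choose $C_2$ so large that
$$
b_{j+k}|\mathcal B_j|^{1/p}\le L^{-3}\omega. \tag{6.8}
$$

Let $g_-$ and $g_+$ be the pointwise infimum and supremum of $\mathcal G$. They are non-decreasing, and take their values in $I_Q$ on each flat cell $Q$. On $A_j$, define
$$
\tau=\Gamma+\operatorname{osc}_{j+k}g_-+\operatorname{osc}_{j+k}g_++12\eta b_j+4\sum_{i=j_1}^Jb_{i+k}1_{\mathcal B_i}.
$$
Lemma 2.1 and (6.4)–(6.8) give
$$
\|\tau1_A\|_p\le C(\eta\omega+\gamma). \tag{6.9}
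$$

We record two properties of $\tau$. First,
$$
f-\tau\le g_-\le g_+\le f+\tau\quad\text{on }\textstyle\bigcup_i\mathcal B_i. \tag{6.10}
$$
Indeed, let $x\in\mathcal B_i$, and let $q$ be its cell of level $i+k$. Then $|f(x)-f_q|\le\Gamma(x)$ and $|f_q-(g_0)_q|\le b_{i+k}$, while $(g_0)_q$ is within $3b_i$ of both $g_\pm(x)$. Second,
$$
g_--\tau\le f\le g_++\tau\quad\text{on }A. \tag{6.11}
$$
On $\mathcal B_j$ this follows from (6.10). If $x\in A_j\setminus\mathcal B_j$, its cell $q$ of level $j+k$ is not a marked item. So $f_q\le\sup_{\mathcal G}g_q+6\eta b_j\le\sup_qg_++6\eta b_j$, which gives the upper bound. The lower bound is symmetric.

**Step 4: conclusion.** We show that
$$
f(x)-f(y)\le2\tau(x)+2\tau(y)\quad\text{for all }x\le y\text{ in }A. \tag{6.12}
$$
If $x$ or $y$ lies in some $\mathcal B_i$, this follows from (6.10), (6.11) and the monotonicity of $g_\pm$. Otherwise, let $x\in A_i$, $y\in A_{i'}$ and $j=\max(i,i')$.

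Suppose first that $|i-i'|>k$. By monotonicity, $g_+(x)-g_-(y)$ is at most the value of $g_+-g_-$ at either point. Hence it is at most $3b_{\min(i,i')}\le3\eta b_j\le\tau(x)+\tau(y)$, and (6.11) gives (6.12).

Suppose next that $|i-i'|\le k$. Both points lie in $S_j$. Let $q\le q'$ be their cells of level $j+k$. If some $g\in\mathcal G$ has $g_{q'}-g_q>6b_j$, then
$$
g_+(x)\le g_q+3b_j<g_{q'}-3b_j\le g_-(y),
$$
and (6.11) again suffices. If not, every pair $(q,r)$ or $(r,q')$ with $r\in[q,q']$ belongs to the family of Step 3. As $q$ and $q'$ are not bad, Lemma 6.3 gives $f_q-f_{q'}\le12\eta b_j$. Thus $f(x)-f(y)\le\Gamma(x)+\Gamma(y)+12\eta b_j$, which proves (6.12).

Apply Lemma 6.1 with tolerance $2\tau$, $g=g_1$ and $\varepsilon=2b_J$. Since $b_J|A^c|^{1/p}\le Cb_J^{1/p}\omega\le n^{-c}\omega$, (6.9) yields
$$
\Delta_p(f)\le C(\eta\omega+\gamma)\le C\ell^4r_n(s,p). \qquad ∎
$$

### 6.6. Proofs of Theorems 3.2 and 4.1

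The level and the upper bound used only (2.1). It remains to prove the lower bound in the three models.

In (4.1) we restrict to $Y_i\in\{-\sigma,\sigma\}$. In (4.1) and (4.2) we may replace the sample size by a Poisson variable of mean $2n$, since this is at least $n$ with probability tending to one. In (1.1) we replace $n$ by $2n$.

We construct uniformly bounded functions $F$, whose $s$-Hölder norms are also uniformly bounded under the alternative. The signal is then
$$
f=f_*+c_0\Big(F-\int F\Big),
$$
where $f_*=1$ for densities, $f_*=0$ otherwise, and $c_0$ is a small constant. Then $f$ is admissible, it lies in $\mathcal F(s,R)$ under the alternative, and $\Delta_p(f)=c_0\Delta_p(F)$.

In each model, the observations on disjoint sets are independent. The likelihood ratios with respect to a reference signal $f_0$ satisfy
$$
\mathbb E_{f_0}[\Lambda_f\Lambda_{f'}]=\exp\Big(2n\int(f-f_0)(f'-f_0)\,\varpi\Big), \tag{6.13}
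$$
where $\varpi$ equals $\sigma^{-2}$, $(\sigma^2-f_0^2)^{-1}$ or $1/f_0$, and is bounded. For each term of $r_n$, we give a prior on $\mathcal M$ and a prior that satisfies the required separation with probability tending to one. The two mixtures will be within $(1-\alpha-\beta)/2$ in total variation, which proves the lower bound.

Fix a smooth $\psi$ supported in $(0,1)^d$, with integral zero, with all first partial derivatives at least $-1$, and with $\partial_1\psi=-1$ on a small cube. For instance, take a narrow odd bump in $x_1-1/2$ times a cutoff function of the other variables. Let $\psi_Q$ be $\psi$ rescaled to the cell $Q$, without normalization.

**Many slight violations, $p<\infty$.** Let $m=L$ and $y=1+m^{-2}$. Lagrange interpolation at the nodes $y_i=(1+\cos(i\pi/m))/2$ gives $\pi(y)=\sum_{i=0}^ma_i\pi(y_i)$ for all polynomials $\pi$ of degree at most $m$. The $a_i$ alternate in sign, so
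$$
\sum_i|a_i|=T_m(2y-1)\le\cosh2<4 .
$$
Normalize the measures $\sum a_i^+\delta_{y_i}$ and $\delta_y+\sum a_i^-\delta_{y_i}$. We obtain laws $\mu_0$ on $[0,1]$ and $\mu_1$ on $[0,y]$ that have the same first $m$ moments, with $\mu_1(\{y\})\ge1/4$.

Take a dyadic $h\asymp(L/n)^{1/(2s+d)}$ and a non-decreasing $\varphi$. Let $\mathcal C$ be the set of cells of side $h$ on which $\varphi'(x_1+\dots+x_d)=h^{s-1}$ almost everywhere. Put
$$
F_\xi(x)=\varphi(x_1+\dots+x_d)+h^s\sum_{Q\in\mathcal C}\xi_Q\psi_Q(x).
$$
If $s\ge1$, take $\varphi(t)=h^{s-1}t$, so that $\mathcal C$ has volume $\nu=1$.

If $s<1$, let $\varphi(0)=0$, and let $\varphi'$ equal $h^{s-1}$ on the intervals $[ih^s,ih^s+(d+1)h]$, $i\ge0$, and zero elsewhere. An increment of $\varphi$ over a length $t\le d$ is at most $h^{s-1}t$, and also at most $C(h^s+t)$. It is therefore at most $Ct^s$. Each of these intervals that lies in $[1/2,1]$ contributes at least $ch^{1-d}$ cells to $\mathcal C$. So $\mathcal C$ has volume $\nu\ge ch^{1-s}$.

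Draw the $\xi_Q$ independently from $\mu_0$ or from $\mu_1$. Under $\mu_0$, we have $F_\xi\in\mathcal M$. If $\xi_Q=y$, then $\partial_1F_\xi=-h^{s-1}m^{-2}$ on a subcube of $Q$ of side $ch$. So under $\mu_1$, with probability tending to one,
$$
\Delta_p(F_\xi)\ge c\,h^s\nu^{1/p}L^{-2}. \tag{6.14}
$$

Use $\xi=0$ as the reference signal. On one cell, (6.13) reads $\exp(\zeta\xi\xi')$ with $\zeta\le Cc_0^2L$. By expanding the exponential, the squared $\mathbb L_2$ distance between the two mixed likelihood ratios equals
$$
\sum_{i>m}\frac{\zeta^i}{i!}\Big(\int\xi^i\,d(\mu_1-\mu_0)\Big)^2\le\sum_{i>L}\Big(\frac{4e\zeta}L\Big)^i\le n^{-4},
$$
for $c_0$ small. There are at most $n$ cells, so the total variation distance is at most $1/n$.

Thus (6.14) gives the first term of (3.3) for $s\ge1$, and the second for $s<1$. The first term for $s<1$ follows from the case $s=1$, since $\mathcal F(1,R)\subset\mathcal F(s,R)$.

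**Signal detection.** These two constructions are classical [17]. Both use $F=0$ as the null signal.

Take $h\asymp n^{-2/(4s+d)}$ and $F=h^s\sum_Q\xi_Q\psi_Q$, with independent uniform signs. Then $\Delta_p(F)\ge ch^s$. By (6.13), the $\chi^2$ divergence is $(\cosh\zeta)^{h^{-d}}-1$ with $\zeta\le Cc_0^2nh^{2s+d}$, which is small for small $c_0$. This gives $n^{-2s/(4s+d)}$.

Take $h\asymp(L/n)^{1/(2s+d)}$ and $F=h^s\psi_Q$, with $Q$ uniformly distributed. Then $\Delta_\infty(F)\ge ch^s$, and the divergence is at most $h^d\exp(Cc_0^2L)\to0$. This gives the first line of (3.4).

**A violation along an edge.** By (6.13), it suffices to exhibit $F$ and $g\in\mathcal M$ with $\|F-g\|_2^2\le C/n$. Write $w=x_2+\dots+x_d$, and take
$$
F=x_1(w-a),\qquad g=x_1(w-a)_+,\qquad a=n^{-1/(d+1)}.
$$
Then $\|F-g\|_2^2\le Ca^{d+1}$. On $\{w\le a/2\}$, which has measure $ca^{d-1}$, we have $\partial_1F\le-a/2$. So $\Delta_p(F)\ge ca^{1+(d-1)/p}$. This gives the last term of (3.3) for $s\ge1$, and the third line of (3.4).

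**The critical case $\theta=0$, $p=\infty$.** Here $\kappa=\min(s,2)$ satisfies $(\kappa-1)(d-1)=1$. Put $a=(n\log n)^{-1/(d+1)}$, $t_0=a^{1/s}$ and
$$
H=w(x_1+w)^{\kappa-1},\qquad F=H-a\log(x_1+t_0).
$$
If $\kappa=2$, then $H$ is a polynomial. Otherwise $\kappa=s$, and $H$ is homogeneous of degree $s$ and smooth away from the origin. Since $at_0^{-s}=1$, the $s$-Hölder norm of $F$ is bounded in both cases. On the edge $w=0$ we see that
$$
\Delta_\infty(F)\ge ca\log(1/a)\asymp(\log^dn/n)^{1/(d+1)}.
$$

For a large constant $K$, let $t(w)=\min\{1,(Ka/w)^{d-1}\}$ and
$$
g=H-a\log\big(\max\{x_1,t(w)\}+t_0\big).
$$
This function is non-decreasing in $x_2,\dots,x_d$, and in $x_1$ where $x_1<t(w)$. Where $x_1>t(w)$, we have $wx_1^{\kappa-1}>Ka$, and we must check that
$$
\partial_1H=(\kappa-1)w(x_1+w)^{\kappa-2}\ge\frac a{x_1+t_0}.
$$
If $\kappa=2$ or $x_1\ge w$, then $\partial_1H\ge cwx_1^{\kappa-2}\ge cKa/x_1$. Otherwise $\kappa=s$ and $w^s>Ka$, so $\partial_1H\ge cw^{s-1}\ge cK^{1-1/s}a/t_0$. Hence $g\in\mathcal M$ for $K$ large.

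Finally, $F=g$ where $x_1\ge t(w)$, and $0\le F-g\le a\log(t(w)/x_1)$ elsewhere. Therefore
$$
\|F-g\|_2^2\le2a^2\int t(w)\,dx_2\cdots dx_d\le Ca^{d+1}\log(1/a)\le C/n .
$$
This gives the second line of (3.4). ∎

### 6.7. Proof of Proposition 5.1

The linear test and (6.3) use only that the null hypothesis is a convex cone. Applied to the cone of convex functions, they give the upper bound.

For the lower bound, use the first construction of Section 6.6, with all cells and with the trend $h^{s-2}\|x\|^2/2$, where $\|\cdot\|$ is the Euclidean norm. Take $\psi=\chi(\varrho)-\varrho$, where $\varrho=\|x-\mathbf 1/2\|^2/2$. Here $\chi$ is smooth, convex, non-decreasing, constant near $0$, and equal to the identity on $[1/10,\infty)$. A zero integral is not needed in model (1.1), where we take $f=c_0F$.

Then $F_\xi$ is convex when all $\xi_Q\in[0,1]$. If $\xi_Q=y$, its Hessian is $-h^{s-2}m^{-2}$ times the identity on a subcube of $Q$ of side $ch$. So (6.14) holds, with $\nu=1$ and $p=2$, for the distance to the convex functions. The bound on the total variation distance is unchanged. ∎

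## References

[1] Acharya, J., Daskalakis, C. and Kamath, G. (2015). Optimal testing for properties of distributions. *Advances in Neural Information Processing Systems* 28.

[2] Akakpo, N., Balabdaoui, F. and Durot, C. (2014). Testing monotonicity via local least concave majorants. *Bernoulli* 20, 514–544.

[3] Baraud, Y., Huet, S. and Laurent, B. (2003). Adaptive tests of qualitative hypotheses. *ESAIM Probab. Stat.* 7.

[4] Baraud, Y., Huet, S. and Laurent, B. (2005). Testing convex hypotheses on the mean of a Gaussian vector. *Ann. Statist.* 33.

[5] Barlow, R. E., Bartholomew, D. J., Bremner, J. M. and Brunk, H. D. (1972). *Statistical Inference under Order Restrictions*. Wiley.

[6] Berman, P., Raskhodnikova, S. and Yaroslavtsev, G. (2014). $L_p$-testing. *Proc. STOC*.

[7] Blanchard, G., Carpentier, A. and Gutzeit, M. (2018). Minimax Euclidean separation rates for testing convex hypotheses in $\mathbb R^d$. *Electron. J. Stat.* 12.

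[8] Chetverikov, D. (2019). Testing regression monotonicity in econometric models. *Econometric Theory* 35.

[9] Dümbgen, L. (2003). Optimal confidence bands for shape-restricted curves. *Bernoulli* 9.

[10] Dümbgen, L. and Spokoiny, V. (2001). Multiscale testing of qualitative hypotheses. *Ann. Statist.* 29.

[11] Dümbgen, L. and Walther, G. (2008). Multiscale inference about a density. *Ann. Statist.* 36.

[12] Ergün, F., Kannan, S., Kumar, R., Rubinfeld, R. and Viswanathan, M. (2000). Spot-checkers. *J. Comput. System Sci.* 60.

[13] Fang, Z. and Seo, J. (2021). A projection framework for testing shape restrictions that form convex cones. *Econometrica* 89, 2439–2458.

[14] Goldenshluger, A., Juditsky, A. and Nemirovski, A. (2015). Hypothesis testing by convex optimization. *Electron. J. Stat.* 9.

[15] Goldreich, O., Goldwasser, S., Lehman, E., Ron, D. and Samorodnitsky, A. (2000). Testing monotonicity. *Combinatorica* 20.

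[16] Han, Y., Jiao, J. and Mukherjee, R. (2020). On estimation of $L_r$-norms in Gaussian white noise models. *Probab. Theory Related Fields* 177.

[17] Ingster, Yu. I. and Suslina, I. A. (2003). *Nonparametric Goodness-of-Fit Testing under Gaussian Models*. Springer.

[18] Juditsky, A. and Nemirovski, A. (2002). On nonparametric tests of positivity/monotonicity/convexity. *Ann. Statist.* 30, 498–527.

[19] Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113.

[20] Martín-Reyes, F. J. and de la Torre, A. (1994). One-sided BMO spaces. *J. London Math. Soc.* 49.

[21] Song, Y., Chen, X. and Kato, K. (2020). Stratified incomplete local simplex tests for curvature of nonparametric multiple regression. arXiv:2003.09091.

[22] Wang, K. and Ghosal, S. (2022). Posterior contraction and testing for multivariate isotonic regression. arXiv:2211.12595.

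[23] Wongkew, R. (1993). Volumes of tubular neighbourhoods of real algebraic varieties. *Pacific J. Math.* 159.

[24] Wu, Y. and Yang, P. (2019). Chebyshev polynomials, moment matching, and optimal estimation of the unseen. *Ann. Statist.* 47.
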